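\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\renewcommand\theenumi{\alph{enumi}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\Ga}{\widehat{\Gamma}}
\newcommand{\qu}{/\kern-.7ex/}
\newcommand{\on}{\operatorname}
\newcommand{\ev}{\on{ev}}
\newcommand{\Res}{\on{Res}}
\newcommand{\Eul}{\on{Eul}}
\renewcommand{\Re}{\on{Re}}
\renewcommand{\Im}{\on{Im}}

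\begin{document}

\title[Quantum Duistermaat-Heckman measures]{Quantum Kirwan morphism and
Duistermaat-Heckman measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The quantum volume of a Fano manifold is the pairing of its $J$-function with
its Gamma class. For a Fano manifold $X$ with an action of a torus $T$ whose
anticanonical quotient $X \qu T$ is free, we prove that the equivariant quantum
volume of $X$ is the Laplace transform of the quantum volume of $X \qu T$,
corrected by an explicit superpotential. This is an exact form of the quantum
Duistermaat-Heckman formula proposed by Iritani. It follows that the genus zero
Gromov-Witten invariants of this one quotient, with the superpotential,
determine the volumes of the quotients in all chambers. For an arbitrary smooth
projective $T$-variety we prove the formula to all exponential orders, with the
localized gauged potential in place of the $J$-function of the quotient.
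\end{abstract}

\maketitle
\tableofcontents

We use the moduli spaces of gauged maps and the quantum Kirwan morphism of
Woodward \cite{qk1,qk2,qk3}. These relate the Gromov-Witten theory of a variety
to that of its git quotient as formal power series, one chamber at a time. The
classical relation has a global form: by Duistermaat-Heckman \cite{dh}, the
equivariant volume is the Laplace transform of the volume of the quotient, taken
over all chambers at once. Iritani \cite{ir:fourier} proposed that the same
should hold for the {\em quantum volumes} $\Pi^T_X$ and $\Pi_{X \qu T}$ of
Definition \ref{volume} below. These go back to Givental's heuristic on the
volume of the space of holomorphic disks \cite{gi:hom}, see also
Cassia-Longhi-Zabzine \cite{clz}. We prove the following.

\begin{theorem}[Quantum Duistermaat-Heckman formula]\label{main}
Let $X$ be a Fano manifold with an action of a torus $T$. Suppose that the
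semistable locus for the natural linearization of $-K_X$ is non-empty and that
$T$ acts freely on it. Let $Y$ be the quotient and
$\kappa: H_T^*(X) \to H^*(Y)$ the Kirwan map. Then for all
$\omega \in H^2_T(X,\R)$ and all $\lambda$ in the complex Lie algebra $\ft$,
\begin{equation}\label{qdh}
\Pi_X^T(\omega,\lambda) = \int_{\ft_\R^\vee} e^{-t(\lambda)}\,
e^{-W(\omega+t)}\, \Pi_Y(\kappa(\omega+t))\, dt ,
\end{equation}
and the integral converges absolutely. Here
$W(\omega) = \sum_D e^{-\omega_D(k_D)}$. The sum is over the prime divisors $D$
fixed pointwise by a non-trivial one-parameter subgroup, $k_D$ is the
one-parameter subgroup fixing $D$ with normal weight one, and $\omega_D(k_D)$
is the weight of $\omega$ along $D$.
\end{theorem}

Thus the piecewise polynomial Duistermaat-Heckman density is replaced by an
entire function, which is built from a single quotient. Its classical limit
recovers the density in every chamber (Corollary \ref{limit}). In particular,
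the Gromov-Witten invariants of $Y$ compute the volumes of divisors beyond the
nef cone (Corollary \ref{vol}). Theorem \ref{asymptotic} is an asymptotic
version for any smooth projective $X$ and any generic polarization. Theorem
\ref{convergent} shows that the expansion converges for any Fano $X$, in the
chambers adjacent to the anticanonical polarization.

When $X$ is toric and $Y$ is a point, \eqref{qdh} is the equivariant form of
Iritani's formula \cite{ir:int} for the mirror integral over the positive real
locus. When $X$ is a vector space the corresponding Mellin-Barnes formulas are
known, see Borisov-Horja \cite{bh}, Hori-Romo \cite{hr} and Aleshkin-Liu
\cite{al}. The formal counterparts of \eqref{qdh} are Teleman's conjecture
\cite{tel}, studied by Pomerleano-Teleman \cite{pt}, and the reduction
conjecture of Iritani-Sanda described in \cite{ir:fourier}. Gonz\'alez
\cite{gon} proved that the quantum Kirwan morphism intertwines shift operators
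with Novikov monomials. The formal part of our argument, Section \ref{gauged},
combines Woodward's adiabatic limit theorem with the localization computation
of Iritani \cite{ir:shift}, and we claim no novelty for it. The new part is the
passage from formal series to an identity of functions for non-linear $X$.

We obtain the exact formula only for tori and for Fano $X$. We have not been
able to extend Corollary \ref{vol} to all Fano manifolds.

\section{Quantum volumes}

In this section we define the quantum volume and estimate its growth in the
equivariant parameter.

\subsection{Equivariant quantum volumes}

Let $X$ be a smooth connected complex projective variety of dimension $n$ with
an effective action of a torus $T$ of rank $r \ge 1$. Let $\ft_\Z \subset \ft$
be the lattice of one-parameter subgroups. We identify $H_T^*(\on{pt})$ with
the polynomials in $\lambda \in \ft$, so that
$\ft_\R^\vee \subset H^2_T(X,\R)$. Lebesgue measures on $\ft_\R$ and
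$\ft_\R^\vee$ are normalized by the lattices. Curve classes are taken modulo
torsion. Write $c = c_1^T(TX)$.

For a component $F$ of the fixed point set, let $A_F$ be the set of weights of
its normal bundle. Since the action is effective, $A_F$ spans $\ft^\vee$. The
equivariant Chern roots of the normal bundle are
$\nu_i = \alpha_i(\lambda) + (\text{nilpotent})$ with $\alpha_i \in A_F$. For
$\omega \in H^2_T(X)$ let $\omega_F \in \ft^\vee$ be the restriction to a point
of $F$. Set
$$ \HH_F = \bigcup_{\alpha \in A_F} \{ \lambda \in \ft \ | \
\alpha(\lambda) \in \Z \}, \qquad \HH = \bigcup_F \HH_F .$$
The Gamma class of a manifold $Z$ with Chern roots $x_i$ is
$\Ga_Z = \prod \Gamma(1+x_i)$. The coefficients of the equivariant $J$-function
are $J_0(z) = 1$ and
$$ J_d(z) = \ev_* \frac{[\overline{\M}_{0,1}(X,d)]^{\on{vir}}}{z(z-\psi)},
\qquad d \neq 0 .$$
We write $J_d = J_d(-1)$. By homogeneity nothing is lost in fixing $z$.

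\begin{definition}[Quantum volume]\label{volume}
For $\omega \in H^2_T(X,\C)$ let
$$ g_{F,d}(\omega,\lambda) = e^{-(d,\omega)}\, (e^{\omega} J_d)|_F\ \Ga_F
\prod_i \Gamma(\nu_i) \in H^*(F), \qquad \Pi_{F,d} = \int_F g_{F,d} .$$
By localization $\sum_F \Pi_{F,d}$ has Taylor series
$e^{-(d,\omega)} \int_X e^\omega \Ga_X J_d$ at $\lambda = 0$. If $X$ is Fano,
the {\em equivariant quantum volume} is
$$ \Pi_X^T(\omega,\lambda) = \sum_{F,d} \Pi_{F,d}(\omega,\lambda) .$$
The {\em quantum volume} of a Fano manifold $Y$ is
$\Pi_Y(\omega) = \sum_d e^{-(d,\omega)} \int_Y e^\omega \Ga_Y J^Y_d$, where
$J^Y_d$ is defined in the same way without a group action.
\end{definition}

\begin{example}[Projective line]
Let $X = \PP^1$ with tangent weights $\pm\lambda$, and let $\omega$ have
weights $a$ and $-b$ at the two fixed points. Then
$$ \Pi_X^T = \sum_{d \ge 0} \frac{(-e^{-a-b})^d}{d!}
\left( e^{a\lambda}\Gamma(\lambda-d) + e^{-b\lambda}\Gamma(-\lambda-d) \right).$$
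Formula \eqref{qdh} is the representation of this Bessel function as
$\int_\R \exp(-t\lambda - e^{-a-t} - e^{-b+t})\,dt$.
\end{example}

\begin{lemma}\label{poles}
$J_d|_F$ is a rational function of $\lambda$ with poles in $\HH_F$.
\end{lemma}

\begin{proof}
Consider a $T$-fixed stable map whose marking maps to $F$. If the marked
component is contracted then $\psi$ has weight zero. Otherwise it has weight
$-\alpha/j$ for some $\alpha \in A_F$ and $j \ge 1$. So a product $P(\psi)$ of
factors $\psi$ and $\psi + \alpha/j$ vanishes on all fixed loci over $F$. By
virtual localization \cite{gp}, $P(-1) J_d|_F$ is the restriction to $F$ of the
virtual push-forward of $(P(-1)-P(\psi))/(1+\psi)$. This is polynomial in
$\lambda$.
\end{proof}

\subsection{Growth estimates}

\begin{remark}[Removable poles]\label{circle}
Consider the hyperplanes on which one of finitely many non-zero integral linear
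forms takes an integer value. Fix a vector $e$ on which none of the forms
vanishes, and $\delta > 0$. Each disk
$\{\lambda + \zeta e, |\zeta| \le \delta\}$ comes near a bounded number of the
hyperplanes. So it contains a circle centered at $\lambda$ whose distance from
all of them is at least some $\delta' > 0$ independent of $\lambda$. By the
maximum principle, the estimates below extend across any of these hyperplanes
along which the function in question is holomorphic. The same holds for locally
uniform convergence.
\end{remark}

\begin{proposition}\label{growth}
Fix $\delta, R > 0$, and let $\lambda$ have distance at least $\delta$ from
$\HH_F$. There are constants $C,\epsilon > 0$, locally uniform in
$\omega \in H^2_T(X,\R)$, for which the following hold.
\begin{enumerate}
\item {\rm (A single degree)} For fixed $d$ and $|\Re \lambda| \le R$, we have
$\Vert g_{F,d} \Vert \le C e^{-\epsilon|\lambda|}$.
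\item {\rm (Vertical decay)} If $X$ is Fano and $|\Re\lambda| \le R$ then
$\sum_d \Vert g_{F,d} \Vert \le C e^{-\epsilon|\lambda|}$. This persists for
complex $\omega$ with small imaginary part.
\item {\rm (Global growth)} If $X$ is Fano then
$$ \sum_d \Vert g_{F,d} \Vert \le C \exp\big( c_F(\Re\lambda)
\log(2+|\lambda|) + C|\lambda| \big) .$$
The orders of the poles of $g_{F,d}$ are bounded independently of $d$ and of
the hyperplane.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $y$ stay a fixed distance from the integers. Stirling's formula and the
reflection formula give
$|\Gamma(y)| \le C \exp(\Re y \, \log(2+|y|) + C|y|)$. For bounded $\Re y$
they give $|\Gamma(y)| \le C(1+|y|)^C e^{-\pi|\Im y|/2}$. The derivatives
satisfy the same bounds by Cauchy's inequality. For $y = \alpha(\lambda)$,
replacing $\log(2+|y|)$ by $\log(2+|\lambda|)$ changes the exponent by
$O(1+|\lambda|)$. Since $A_F$ spans, (a) follows from Lemma \ref{poles}.

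Suppose that $X$ is Fano, and put $\rho = 2 + |\lambda|$. We have
$c_F = \sum_i \alpha_i$, and $|(d,\omega)| \le C (d,c)$ for effective $d$. So
for the estimates in (b) and (c) it suffices to show that for every $B$
\begin{equation}\label{jbound}
\sum_d B^{(d,c)} \Vert J_d|_F \Vert \le C e^{C\rho},
\quad \text{resp. } \le C e^{C\rho^\theta} \text{ if } |\Re\lambda| \le R,
\end{equation}
for some $\theta < 1$.

Let $L_0$ be the identity of $H_T^{\on{even}}(X)$, and let
$L_d\, a = -\ev_{2*}(\ev_1^* a/(1+\psi_2))$, the virtual push-forward from
$\overline{\M}_{0,2}(X,d)$. Then $L_d 1 = J_d$. Write small quantum
multiplication by $c$ as $\sum_d q^d U_d$. The quantum differential equation
\cite{gi:eq} reads
\begin{equation}\label{qde}
\big( \on{ad}(U_0) - (d,c) \big) L_d = \sum_{d' \neq 0} L_{d-d'} U_{d'} .
\end{equation}
Here $U_{d'}$ raises complex degree by $1-(d',c)$, and vanishes for
$(d',c) > n+1$. Choose a homogeneous basis over $\C[\ft]$ and conjugate all
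matrices by $\rho^{\deg}$. This changes norms by at most a fixed power of
$\rho$. Afterwards $\Vert U_0 \Vert \le C\rho$, and $\Vert U_{d'} \Vert \le C$
for $d' \ne 0$.

The eigenvalues $\mu_1,\ldots,\mu_M$ of $\on{ad}(U_0)$ are integral linear
forms $(c_{F'} - c_{F''})(\lambda)$. By \eqref{qde} the denominator of $L_d$
divides $\prod_{j \le (d,c)} \prod_l (j - \mu_l)$. So its poles have order at
most $M$, which proves the last assertion of (c).

By Lemma \ref{poles} and Remark \ref{circle} we may assume that each $\mu_l$
has distance at least $\delta'$ from the positive integers. By Cramer's rule
$$ r_j := \Vert (\on{ad}(U_0) - j)^{-1} \Vert
\le C (\rho+j)^{M-1} \prod_l |j-\mu_l|^{-1} .$$
The numbers $\ell_j = \sum_{(d,c) = j} \Vert L_d \Vert$ satisfy
$\ell_j \le C r_j (\ell_{j-1} + \cdots + \ell_{j-n-1})$. Hence
$\ell_j \le C^j \max_S \prod_{i \in S} r_i$, the maximum over subsets
$S \subset \{1,\ldots,j\}$ with at least $j/(n+1)$ elements. If
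$r_i \le C i^{-1/2} u_i$ with $u_i \ge 1$, it follows that
$$ \ell_j \le C^j \big( \lceil j/(n+1) \rceil ! \big)^{-1/2}
\prod_{i \ge 1} u_i .$$
In general take $u_i = \prod_l \max(1, (\rho+i)/4|i-\mu_l|)$. Then $u_i = 1$
for $i \ge C\rho$, and each $l$ contributes to $\prod_i u_i$ at most
$$ (C\rho/\delta')^2 \prod_{i \ge 1} \max(1, C\rho/i)^2 \le C e^{C\rho} .$$
If $|\Re\lambda| \le R$ then $|i - \mu_l| \ge i/C$, and we may take
$u_i = \max(1, i^{-1/2}(\rho/i)^{M-1})$. With $\theta = (M-1)/(M-\frac12)$ this
is $\max(1,\rho^\theta/i)^{M-1/2}$, so that $\prod_i u_i \le e^{M\rho^\theta}$.
This proves \eqref{jbound}.
\end{proof}

The same recursion without a group action shows that $\Pi_Y$ converges
absolutely and is entire, for any Fano manifold $Y$.

\section{Gauged maps from weighted projective lines}\label{gauged}

In this section we identify the Laurent expansion of $\Pi_{F,d}$ at a rational
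point of $\ft$ with a fixed point contribution for a space of gauged maps.
Stacky domains are needed even when the quotient is free, because of the finite
stabilizers in the unstable locus.

\subsection{Localized gauged potentials}

Let $k \in \ft_\Q$, and let $N$ be the least positive integer with
$Nk \in \ft_\Z$. Let $X_k$ be the fixed point set of $\exp(2\pi i k) \in T$.
Consider
$$ E_k = [X \times (\C^2 - 0)/\C^\times] \to \PP[1,N], \qquad
s(x,v_0,v_1) = (s^{Nk}x, s v_0, s^N v_1) .$$
Write $0 = [1,0]$ and $\infty = [0,1] \cong B\mu_N$. The {\em rotation} action
is $u(x,v_0,v_1) = (x,u^{-1}v_0,v_1)$. We denote by $z$ its weight on the
tangent line at $0$. It is trivial on the fiber over $\infty$. On the fiber
over $0$ its effect is to replace $\lambda$ with $\lambda + kz$.

A section of $E_k$ is a map to $[X/T]$, and so has a class
$\beta \in H_2^T(X,\Q)$ with image $k$ in $H_2(BT,\Q)$. The constant sections
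with values in $F$ have the class $\sigma_F(k)$ given by
$(\sigma_F(k),\omega) = \omega_F(k)$.

Let $\M_\beta$ be the stack of genus zero stable sections of $E_k$ of class
$\beta$ with no bubble over $\infty$. It is open in a proper stack of twisted
stable maps \cite{agv}. Its rotation-fixed locus is open and closed in the
rotation-fixed locus of that stack, since a node attaching a bubble at $\infty$
has smoothing parameter of non-zero weight. Evaluation at $\infty$ and rotation
localization therefore define
$$ I_\beta(z) = \ev_{\infty *} [\M_\beta]^{\on{vir}}
\in H_T^*(X_k)((z^{-1})) .$$
This class is homogeneous on each component of $X_k$, so $I_\beta := I_\beta(-1)$
is defined in the completion of $H_T^*(X_k)$ by degree. Let
$\Ga_k = \prod \Gamma(1+\nu-f)$. The product is over the equivariant Chern
roots $\nu$ of $TX|_{X_k}$, and $f \in [0,1)$ is such that $\exp(2\pi i k)$
acts on the corresponding eigenbundle by $e^{2\pi i f}$.

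\begin{proposition}[Expansion at a rational point]\label{shift}
For $\beta = \sigma_F(k) + d$, the expansion at $\lambda = 0$ is
$$ \Pi_{F,d}(\omega,\lambda - k) = e^{-(\beta,\omega)} \int_F
\frac{(e^\omega\, \Ga_k\, I_\beta)|_F}{\Eul(N_{F/X_k})} .$$
\end{proposition}

\begin{proof}
Apply virtual localization for $T$ and the rotation, as in
\cite[Section 3]{ir:shift}. A fixed point of $\M_\beta$ over $F$ is a constant
section together with a $T$-fixed stable map of class $d$ in the fiber over
$0$. The stable map and the node contribute $J_d(z)|_F$ evaluated at
$\lambda + kz$.

The root $\nu_i$ gives a line bundle of degree $m_i = \alpha_i(k)$ on the
constant section. Its $H^0$ has weights $\nu_i + bz$ for $0 \le b \le m_i$, and
its $H^1$ has weights $\nu_i + bz$ for $m_i < b < 0$, where $b \in m_i + \Z$.
At $z = -1$ the inverse Euler class is
$$ \frac{\prod_{m_i < b < 0} (\nu_i - b)}{\prod_{0 \le b \le m_i} (\nu_i - b)}
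= \frac{\Gamma(\nu_i - m_i)}{\Gamma(1 + \nu_i - \{m_i\})} .$$
Hence $I_\beta|_F / \Eul(N_{F/X_k})$ is the product of these ratios with
$J_d|_F(\lambda-k)$. Multiplication by $\Ga_k|_F$ cancels the denominators and
supplies $\Ga_F$. Finally, the substitution $\lambda \mapsto \lambda-k$
multiplies $e^\omega|_F$ by $e^{-\omega_F(k)}$.
\end{proof}

\begin{corollary}\label{entire}
If $X$ is Fano then $\Pi_X^T(\omega,\lambda)$ is entire in $\lambda$. For real
$\omega$ it decays exponentially on every tube $|\Re\lambda| \le R$.
\end{corollary}

\begin{proof}
By Proposition \ref{growth} the sum is meromorphic, with poles in $\HH$. Near a
rational point $-k$, group the terms according to $\beta = \sigma_F(k)+d$. By
Proposition \ref{shift} each group is an equivariant integral over $X_k$, so it
has no pole along the hyperplanes through $-k$. By Remark \ref{circle} neither
has the sum. Every hyperplane of $\HH$ contains a rational point. The decay
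follows from Proposition \ref{growth} (b) and Remark \ref{circle}.
\end{proof}

\begin{definition}[Generic polarizations]
The equivariant first Chern class $\eta$ of an ample linearized line bundle is
a {\em generic polarization} if, for every $F$, the weight $\eta_F$ lies in no
proper subspace spanned by elements of $A_F$. In this case every semistable
point has finite stabilizer. Let $\kappa_\eta$ denote restriction to the
quotient stack of the semistable locus. For $\beta$ with image $k$ set
$$ \Phi^\eta_\beta(\omega) = e^{-(\beta,\omega)} \int_{X_k \qu_\eta T}
\kappa_\eta( e^\omega\, \Ga_k\, I_\beta ) .$$
\end{definition}

\begin{lemma}[Positivity of energy]\label{positive}
Let $\eta$ be an ample linearization for which stable equals semistable. If
$\kappa_\eta(I_\beta(z)) \neq 0$ then $\beta = 0$ or $(\beta,\eta) > 0$.
Finitely many such $\beta$ satisfy any given bound on $(\beta,\eta)$. Also
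$I_0 = 1$.
\end{lemma}

\begin{proof}
There is a rotation-fixed section whose value $x$ at $\infty$ is stable. Its
principal component is $w \mapsto w^k x$ in the coordinate $w = v_1/v_0^N$.
Comparing weights at $0$ and $\infty$ shows that this component has class
$\sigma_F(k)$ for some $F$, and that its $\eta$-degree is the maximum of $k$ on
the weight polytope of $x$. Finitely many polytopes occur, and each contains
the origin in its interior. So the degree is at least $\epsilon|k|$. Bubbles
have positive degree. The order of $\exp(2\pi i k)$ is bounded, since it fixes
a stable point. The claims follow.
\end{proof}

Suppose that $T$ acts freely on the semistable locus, with quotient $Y$. Then
only $k \in \ft_\Z$ contribute. The quotient by $T$ of the part of the
rotation-fixed locus of $\M_\beta$ over the semistable locus is the stack of
rotation-fixed gauged maps from $\PP^1$, in the large area chamber, with no
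bubble or base point at $\infty$. Its obstruction theory
\cite[Section 6]{qk2} differs from that of $\M_\beta$ only by the constant
bundle $\ft$. Thus
$$ I(z) = \sum_\beta q^\beta \kappa(I_\beta(z)) $$
is Woodward's localized gauged potential without insertions. We use the
following result, in which curve classes of $Y$ are pushed forward to
$H_2^T(X)$.

\begin{theorem}[Localized adiabatic limit theorem, {\cite[Section 9]{qk3}}]
\label{adiabatic}
$I(z)$ is the $J$-function of $Y$ evaluated at the image of $0$ under the
rotation-equivariant quantum Kirwan morphism. In particular $-zI(-z)$ lies on
Givental's Lagrangian cone of $Y$.
\end{theorem}

\subsection{The anticanonical quotient}

\begin{proposition}\label{mirror}
Under the hypotheses of Theorem \ref{main}, let $\eta$ be a generic
polarization with the same semistable locus as $c$. Then
$$ \sum_\beta \Phi_\beta^\eta(\omega) = e^{-W(\omega)}\, \Pi_Y(\kappa(\omega)),$$
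and the sum converges absolutely for all $\omega$.
\end{proposition}

\begin{proof}
The stack $\M_\beta$ has virtual dimension $n + (\beta,c)$, so $I_\beta(z)$ has
complex degree $-(\beta,c)$. By Lemma \ref{positive} applied to $c$,
$$ I(z) = 1 + w(q)/z + O(z^{-2}), \qquad
w(q) = \sum_{(\beta,c)=1} w_\beta q^\beta, \quad w_\beta \in \Q .$$
Theorem \ref{adiabatic} and the string equation give
$I(z) = e^{w(q)/z} \sum_d q^d J^Y_d(z)$.

We compute $w_\beta$ from the rotation-fixed sections through a general point
$x$ at $\infty$. For $k = 0$ there are none, since a rational curve through $x$
has anticanonical degree at least two. For $k \neq 0$, the limit of $w^k x$ as
$w \to 0$ lies in the component of the fixed set of $k$ whose normal weights
are all positive. The anticanonical degree of the principal component is the
sum of these weights. So $(\beta,c) = 1$ forces this component to be a divisor
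$D$, with $k = k_D$ and no bubble. The section then has normal bundle
$\mO(1) \oplus \mO^{n-1}$. It is unobstructed, and its one-dimensional space of
deformations fixing $x$ has weight $z$. Hence $w_\beta = 1$, and $w(q)$ becomes
$W(\omega)$ for $q^\beta = e^{-(\beta,\omega)}$.

The bundle $TX$ descends to an extension of $TY$ by a trivial bundle. So
$\kappa(\Ga_X) = \Ga_Y$ and $Y$ is Fano. Setting $z=-1$ and integrating gives
the formula, and the right-hand side is a product of absolutely convergent
series.
\end{proof}

\section{Mellin-Barnes integrals}

In this section we expand the Fourier transform of a single fixed point
contribution into residues, and give a criterion for the expansion to converge.
Let $A \subset \ft_\Z^\vee$ be a finite spanning set of non-zero forms. Let
$\HH_A$ be the union of the hyperplanes $\alpha(\lambda) \in \Z$ for
$\alpha \in A$, and fix $b \in \ft_\R - \HH_A$. An {\em edge} is a primitive
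vector $v \in \ft_\Z$ such that $v^\perp$ is spanned by elements of $A$. We
call $\chi \in \ft_\Z^\vee$ {\em generic} if $\chi(v) \neq 0$ for all edges.

\subsection{Asymptotic expansions}

We recall the residue of Jeffrey-Kirwan \cite{jk}, see also Brion-Vergne
\cite{bv}. Let $\chi$ be generic and let $b' \in \ft_\R$. Consider germs at $0$
of meromorphic functions, or formal such germs, with poles along hyperplanes
$\alpha = 0$ where $\alpha \in A$ and $\alpha(b') \neq 0$. There is a unique
linear functional $\Res^{b'}_\chi$ with the following values on
$f = h/\prod_{i=1}^p \alpha_i^{n_i}$, for $h$ regular and the $\alpha_i$
linearly independent. If $p < r$ the value is zero. If $p = r$, write
$\chi = \sum \chi_i \alpha_i$. The value is zero unless
$\chi_i \alpha_i(b') > 0$ for all $i$, and then it is
$$ |\det(\alpha_1,\ldots,\alpha_r)|^{-1} \prod_i \on{sgn}(\chi_i) $$
times the coefficient of $(\alpha_1 \cdots \alpha_r)^{-1}$ in $f$.

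\begin{theorem}[Residue formula, \cite{jk,gk}]\label{jk}
Let $Z$ be a smooth projective $T$-variety with a generic polarization $\eta$.
Let $b' \in \ft_\R$ be non-zero on all normal weights of the fixed components.
Then for $\gamma \in H_T^*(Z)$,
$$ \sum_F \Res_{\eta_F}^{b'} \int_F \frac{\gamma|_F}{\Eul(N_{F/Z})}
= \int_{Z \qu_\eta T} \kappa_\eta(\gamma) ,$$
where the quotient is taken as a stack.
\end{theorem}

Both sides vanish on components of $Z$ with positive-dimensional generic
stabilizer.

\begin{lemma}\label{expand}
Let $g$ be meromorphic on $\ft$ with poles in $\HH_A$. Suppose that $g$ decays
exponentially on every tube $|\Re\lambda| \le R$, at any fixed distance from
$\HH_A$. For generic $\chi$ there is an asymptotic expansion as
$s \to +\infty$,
$$ \frac{1}{(2\pi)^r} \int_{\ft_\R} e^{s\chi(b+i\xi)} g(b+i\xi)\, d\xi \ \sim \
\sum_{k \in \ft_\Q} \Res_\chi^{b+k}
\big( e^{s\chi(\lambda-k)} g(\lambda-k) \big) .$$
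Each term is $e^{-s\chi(k)}$ times a polynomial in $s$. The non-zero terms have
$k$ in a fixed lattice and satisfy $\chi(b+k) \ge \epsilon|b+k|$, where the
lattice and $\epsilon > 0$ depend only on $A$ and $\chi$.
\end{lemma}

\begin{proof}
A non-zero term requires a basis $\alpha_i \in A$ with $\alpha_i(k) \in \Z$ and
$\chi_i \alpha_i(b+k) > 0$ for all $i$. Summing over $i$ gives the last
assertion.

On a given tube write $g = h/\prod \ell$, a finite product of affine forms
$\ell = \alpha - j$ with $h$ holomorphic. By Remark \ref{circle} and Cauchy's
inequality, $h$ and its derivatives decay exponentially on any smaller tube. By
partial fractions, $1/\prod\ell$ is a linear combination of fractions
$1/\prod_{i=1}^p \ell_i^{n_i}$ in which the linear parts $\alpha_i$ of the
$\ell_i$ are independent. Both sides are linear, so we may treat one such
fraction. We move the contour by a large amount $L$, having chosen the tube
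wide enough to allow this.

If $p<r$, there is an edge $v$ with $\alpha_i(v) = 0$ for all $i$ and
$\chi(v) < 0$. Translation by $Lv$ crosses no pole, and shows that the integral
is $O(e^{s\chi(b+Lv)})$. All residues of this fraction vanish.

If $p=r$, use the coordinates $y_i = \alpha_i(\lambda)$, and let $-k$ be the
common zero of the $\ell_i$. Move the line of integration of each $y_i$ by
$-\on{sgn}(\chi_i)L$. For large $L$ it crosses its pole exactly when
$\chi_i\alpha_i(b+k) > 0$. The term in which the residue is taken in every
variable is the stated one. In every other term at least one variable has been
moved by $L$, and the rest have been moved in directions that decrease $\chi$.
So these terms are $O(s^C e^{s(\chi(b) - L\min|\chi_i|)})$. The same bound
holds for a residue at a point which has not been reached. Since $L$ is
arbitrary the lemma follows.
\end{proof}

\subsection{Convergence}

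An asymptotic expansion does not determine a function. We show that the
monodromy in $e^{-s}$ is quasi-unipotent, which rules out a remainder that is
smaller than every exponential. The contour deformation is of the kind used by
Atiyah-Bott-G{\aa}rding \cite{abg}.

\begin{proposition}\label{nilsson}
Let $G(x,\lambda)$ be holomorphic for $|x| < 1$ and $\lambda \notin \HH_A$,
with poles of bounded order along $\HH_A$. Suppose that, uniformly in $x$ and
at any fixed distance from $\HH_A$, it decays exponentially on tubes and
satisfies
\begin{equation}\label{gbound}
|G(x,\lambda)| \le C \exp\big( m(\Re\lambda) \log(2+|\lambda|)
+ C|\lambda| \big)
\end{equation}
for some $m \in \ft_\R^\vee$. Let $\chi$ be generic, with $\chi(v)m(v) \ge 0$
for all edges $v$. Then there are $M, N \ge 1$ such that for large real $s$
$$ \varphi(s) := \int_{\ft_\R} e^{s\chi(b+i\xi)} G(e^{-s}, b+i\xi)\, d\xi
= \sum_{j < M} s^j f_j(e^{-s/N}) ,$$
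with each $f_j$ meromorphic near $0$.
\end{proposition}

\begin{proof}
{\em Step 1: Bending the contour.} For a unit vector $\xi_0 \in \ft_\R$, the
forms in $A$ that vanish on $\xi_0$ do not span, so they vanish on some edge
$v_0$. Choose its sign so that $\chi(v_0) < 0$. Then $m(v_0) \le 0$. Use the
constant vector $v_0$ on a neighborhood of $\xi_0$ in the sphere whose closure
avoids the kernels of the other forms. A partition of unity, homogeneous
extension and rescaling give a Lipschitz map $V: \ft_\R \to \ft_\R$ with
$$ \chi(V(\xi)) \le -\epsilon|\xi|, \quad m(V(\xi)) \le 0, \quad
|V(\xi)| \le |\xi|/2, \quad |\alpha(V(\xi))| \le C|\alpha(\xi)| $$
for all $\alpha \in A$. The last inequality holds because $\alpha(V)$ vanishes
on a conical neighborhood of $\ker\alpha$. Since $\alpha(b) \notin \Z$, it
implies that the contours
$$ \Lambda_\tau = \{ b + i\xi + \tau V(\xi) \}, \qquad 0 \le \tau \le 1, $$
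stay a positive distance from $\HH_A$. On them $|G| \le Ce^{C|\xi|}$ by
\eqref{gbound}.

Insert the factor $e^{a\langle\lambda,\lambda\rangle}$ with $a > 0$, using the
complex bilinear extension of the inner product. It has Gaussian decay on all
the $\Lambda_\tau$, so by Stokes' theorem the integral is independent of
$\tau$. Let $a \to 0$. For large real $s$, dominated convergence applies at
$\tau=0$ and $\tau=1$. Up to a constant factor,
\begin{equation}\label{bent}
\varphi(s) = \int_{\Lambda_1} e^{s\chi(\lambda)} G(e^{-s},\lambda)\, d\lambda .
\end{equation}
The right-hand side is holomorphic and $O(e^{C|s|})$ in a sector
$\Re s > C(1+|\Im s|)$.

{\em Step 2: Cancelling poles.} Let $p$ bound the orders of the poles. For an
edge $v$ consider the function on $T = \ft/\ft_\Z$,
$$ P_v = \prod_{\alpha \in A,\ \alpha(v) \neq 0}
(e^{2\pi i \alpha(\lambda)} - 1)^p .$$
At a common zero of the $P_v$, the forms $\alpha$ with $\alpha(\lambda) \in \Z$
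lie in no $v^\perp$, so they span. The common zeros are therefore finitely many
torsion points. By the Nullstellensatz there are $M, N$ and Laurent polynomials
$h_v$ on $T$ with
\begin{equation}\label{null}
(e^{2\pi i N \chi(\lambda)} - 1)^M = \sum_{v,\ \chi(v) < 0} h_v P_v .
\end{equation}
The function $h_v P_v G$ has poles only on hyperplanes parallel to $v$. Away
from these it satisfies \eqref{gbound}, by Remark \ref{circle}. Replace $G$ by
$h_v P_v G$ in \eqref{bent} and translate the contour by $Lv$, for $L \ge 0$.
The distance to the poles does not change. Since $\chi(v) < 0$ and
$m(v) \le 0$, the integrand is bounded by a constant depending on $s$ times
$$ \exp\big( (C(1+|\Im s|) - \epsilon \Re s)(|\xi| + L) \big) .$$
Letting $L \to \infty$ shows that the integral vanishes, for $s$ in a smaller
sector of the same form.

{\em Step 3: Monodromy.} Let $S$ be the translation $s \mapsto s + 2\pi i N$.
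It fixes $e^{-s}$ and multiplies the integrand of \eqref{bent} by
$e^{2\pi i N\chi(\lambda)}$. By \eqref{null} and Step 2,
$(S-1)^M \varphi = 0$ in a sector. Hence $\varphi$ extends to a right
half-plane, where it has the form $\sum_{j<M} s^j f_j(e^{-s/N})$ with $f_j$
holomorphic on a punctured disk. Each $f_j(e^{-s/N})$ is a combination of
$\varphi, S\varphi,\ldots,S^{M-1}\varphi$ with coefficients polynomial in $s$.
So it is $O(e^{C \Re s})$ on a period strip, and $f_j$ is meromorphic.
\end{proof}

\section{Quantum Duistermaat-Heckman measures}

In this section we combine the previous results to prove Theorem \ref{main},
and compute the classical limit.

\subsection{The Fourier transform of the equivariant quantum volume}

For real $\omega$ define
$$ \Psi_d(\omega) = \frac{1}{(2\pi)^r} \int_{\ft_\R}
\sum_F \Pi_{F,d}(\omega,i\xi)\, d\xi .$$
The integrand is regular at $\lambda = 0$, and so has no poles on a thin tube
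around $i\ft_\R$. It decays there by Proposition \ref{growth} (a). We may
therefore integrate over $b + i\ft_\R$ instead, for any small
$b \in \ft_\R - \HH$, and treat the components $F$ separately. If $X$ is Fano
then by Proposition \ref{growth} (b)
$$ \Psi(\omega) := \sum_d \Psi_d(\omega)
= \frac{1}{(2\pi)^r} \int_{\ft_\R} \Pi_X^T(\omega,i\xi)\, d\xi $$
is a real-analytic function on all of $H^2_T(X,\R)$.

\begin{theorem}[Asymptotic formula]\label{asymptotic}
Let $X$ be any smooth projective variety with an effective action of $T$. Let
$\eta$ be a generic polarization and $\omega \in H^2_T(X,\R)$. For every
integer $R \ge 0$, as $s \to +\infty$,
$$ \sum_{(d,\eta) \le R} \Psi_d(\omega + s\eta)
= \sum_{(\beta,\eta) \le R} \Phi^\eta_\beta(\omega+s\eta) + o(e^{-Rs}) .$$
If $X$ is Fano the left-hand side may be replaced by $\Psi(\omega+s\eta)$.
\end{theorem}

\begin{proof}
We have
\begin{equation}\label{ray}
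\Pi_{F,d}(\omega+s\eta,\lambda) = e^{s\eta_F(\lambda)} e^{-s(d,\eta)}
\sum_{j \le n} \frac{s^j}{j!} \int_F (\eta|_F - \eta_F)^j\,
g_{F,d}(\omega,\lambda) .
\end{equation}
Apply Lemma \ref{expand} with $A = A_F$ and $\chi = \eta_F$ to each
coefficient. This expands $\Psi_d(\omega+s\eta)$ as
$$ \sum_{F,k} \Res_{\eta_F}^{b+k}\, \Pi_{F,d}(\omega+s\eta,\lambda-k) .$$
The term indexed by $(F,d,k)$ is a polynomial in $s$ times
$e^{-s(\beta,\eta)}$, where $\beta = \sigma_F(k)+d$. If it is non-zero then
$\eta_F(k) \ge -\eta_F(b)$, and $k$ lies in a fixed lattice. For small $b$ this
gives $\eta_F(k) \ge 0$, that is, $(d,\eta) \le (\beta,\eta)$. So all terms
with $(\beta,\eta) \le R$ occur on the left-hand side, and they are finite in
number.

Fix $\beta$, which determines $k$, and sum over $F$. By Proposition
\ref{shift}, and Theorem \ref{jk} applied to $X_k$ with $b' = b+k$, the sum is
$\Phi^\eta_\beta(\omega+s\eta)$.

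In the Fano case, \eqref{ray} and Proposition \ref{growth} (b) bound the sum of
the remaining $\Psi_d$ by $Cs^n \exp(s(\max_F \eta_F(b) - R - 1))$. This is
$o(e^{-Rs})$ for small $b$.
\end{proof}

\begin{definition}[Adjacent polarizations]
A generic polarization $\eta$ of a Fano manifold is {\em adjacent} if
$\eta_F(v) c_F(v) \ge 0$ for every $F$ and every edge $v$ of $A_F$.
\end{definition}

For example, $jc + \chi$ is adjacent for all large $j$ whenever the character
$\chi$ is non-zero on all the edges.

\begin{theorem}[Convergence]\label{convergent}
Let $X$ be any Fano manifold with an effective action of $T$. Let $\eta$ be an
adjacent polarization and $\omega \in H^2_T(X,\R)$. Then for all large $s$
$$ \Psi(\omega+s\eta) = \sum_\beta \Phi_\beta^\eta(\omega+s\eta) ,$$
where the terms are grouped according to the value of $(\beta,\eta)$.
\end{theorem}

\begin{proof}
By \eqref{ray}, $\Psi(\omega+s\eta)$ is a finite sum of powers of $s$ times
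integrals as in Proposition \ref{nilsson}, with $\chi = \eta_F$ and
$$ G(x,\lambda) = \sum_d x^{(d,\eta)} \int_F (\eta|_F - \eta_F)^j\,
g_{F,d}(\omega,\lambda) .$$
By Proposition \ref{growth} the hypotheses hold with $m = c_F$. So for large
$s$ the function $\Psi(\omega+s\eta)$ is a polynomial in $s$ whose coefficients
are convergent Laurent series in $e^{-s/N}$. Such a function is the sum of its
asymptotic expansion, which is given by Theorem \ref{asymptotic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $T$ acts freely on the semistable locus for $c$, stable equals
semistable, and nearby polarizations have the same semistable locus. Choose an
adjacent polarization $\eta$ among them. By Theorem \ref{convergent} and
Proposition \ref{mirror},
\begin{equation}\label{inverse}
\Psi = e^{-W} \cdot (\Pi_Y \circ \kappa)
\end{equation}
holds at $\omega+s\eta$ for large $s$. Both sides are real-analytic in
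$s \in \R$, so \eqref{inverse} holds at every real $\omega$.

For $t \in \ft_\R^\vee$ we have
$\Pi_X^T(\omega+t,\lambda) = e^{t(\lambda)} \Pi_X^T(\omega,\lambda)$. Thus
$t \mapsto \Psi(\omega+t)$ is the inverse Fourier transform of
$\xi \mapsto \Pi_X^T(\omega,i\xi)$. By Corollary \ref{entire} the contour may
be translated by any real vector, so $\Psi(\omega+t)$ decays faster than any
exponential in $t$. Fourier inversion gives \eqref{qdh} for imaginary
$\lambda$, and both sides are entire.
\end{proof}

\begin{remark}
\begin{enumerate}
\item (Singular anticanonical quotients) If $c$ has strictly semistable points
then several chambers may contain adjacent polarizations. Theorem
\ref{convergent} shows that their series all represent the one real-analytic
function $\Psi$. This may be compared with the crepant wall-crossing formula of
Gonz\'alez-Woodward \cite{gw:wall}, which concerns graph potentials as
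distributions.
\item (Positivity) Since $W$ is convex, Pr\'ekopa's theorem \cite{pr} and
\eqref{qdh} show that if $\Pi_Y$ is positive and log-concave on $H^2(Y,\R)$,
then so is $\Pi_X^T(\cdot,\lambda)$ for every real $\lambda$.
\end{enumerate}
\end{remark}

\subsection{The classical limit}

We keep the hypotheses of Theorem \ref{main}.

\begin{corollary}[Volumes in all chambers]\label{limit}
For every generic polarization $\eta$ of $X$,
$$ \lim_{s \to \infty} s^{r-n}\, e^{-W(s\eta)}\, \Pi_Y(s\kappa(\eta))
= \frac{1}{(n-r)!} \int_{X \qu_\eta T} \kappa_\eta(\eta)^{n-r} .$$
If $X \qu_\eta T$ is empty then $e^{-W(s\eta)}\Pi_Y(s\kappa(\eta))$ decays
faster than any exponential in $s$.
\end{corollary}

\begin{proof}
Combine \eqref{inverse} with Theorem \ref{asymptotic} for $\omega = 0$. By
Lemma \ref{positive} the only term for $R=0$ is
$\int \kappa_\eta(e^{s\eta}\Ga_X)$. This is a polynomial in $s$ with the stated
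leading coefficient. If the quotient is empty then all $\Phi_\beta^\eta$
vanish.
\end{proof}

Recall that the volume of a divisor $D$ on a variety of dimension $m$ is
$\on{vol}(D) = \lim_j m!\, h^0(jD)/j^m$. It equals $D^m$ for nef $D$, but not
in general.

\begin{corollary}[Volumes of divisors]\label{vol}
Suppose that the unstable locus for $c$ has codimension at least two, and let
$m = \dim Y$. For every generic polarization $\eta$ of $X$, the divisor class
$D = \kappa(\eta)$ satisfies
$$ \on{vol}(D) = m! \lim_{s \to \infty} s^{-m}\, \Pi_Y(sD) .$$
If $X$ has Picard number one, then the cohomology ring, Chern classes and genus
zero Gromov-Witten invariants of $Y$ determine the volume of every big divisor
by this formula and continuity.
\end{corollary}

\begin{proof}
A divisor fixed by a one-parameter subgroup is unstable, so $W = 0$. Let $L$ be
the linearized bundle with class $\eta$. By the codimension assumption
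$H^0(Y,jD) = H^0(X,L^j)^T$. Hence $\on{vol}(D)$ is the degree of
$X \qu_\eta T$, and Corollary \ref{limit} applies. Every line bundle on $Y$
extends to a linearized bundle on $X$, which is effective and non-trivial up to
a multiple if the original bundle is big. If $X$ has Picard number one it is
therefore ample. Rays of generic polarizations are dense among the ample
linearizations, and the volume is homogeneous and continuous.
\end{proof}

\begin{example}
\begin{enumerate}
\item (Toric Fano manifolds) If $r = n$ then $Y$ is a point and $W$ is the
usual mirror superpotential. Formula \eqref{qdh} is the equivariant form of the
formula of \cite{ir:int}.
\item (Configurations of points) Let $X = \on{Gr}(k,l)$ with $k,l$ coprime and
$2 \le k \le l-2$, and let $T = (\C^\times)^l/\C^\times$. By the
Gelfand-MacPherson correspondence $Y$ is the symmetric git quotient
$(\PP^{k-1})^l \qu PGL(k)$. The action on the semistable locus is free, since
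stabilizers are connected and stable equals semistable. An unstable point has a
vanishing Pl\"ucker coordinate, and the general point of each Pl\"ucker divisor
is stable, so the codimension assumption holds. Hence the equivariant quantum
volume of the Grassmannian is exactly the Laplace transform of $\Pi_Y$, and
$\Pi_Y$ determines the volume function on the whole big cone of $Y$. For
$\on{Gr}(2,5)$, the quotient $Y$ is the del Pezzo surface of degree five.
\end{enumerate}
\end{example}

\begin{thebibliography}{99}

\bibitem{agv} D.~Abramovich, T.~Graber, and A.~Vistoli.
Gromov-Witten theory of Deligne-Mumford stacks.
{\em Amer. J. Math.}, 130:1337--1398, 2008.

\bibitem{al} K.~Aleshkin and C.-C.~M. Liu.
Higgs-Coulomb correspondence and wall-crossing in abelian GLSMs.
arXiv:2301.01266.

\bibitem{abg} M.~F. Atiyah, R.~Bott, and L.~G{\aa}rding.
Lacunas for hyperbolic differential operators with constant coefficients I.
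{\em Acta Math.}, 124:109--189, 1970.

\bibitem{bh} L.~Borisov and R.~P. Horja.
Mellin-Barnes integrals as Fourier-Mukai transforms.
{\em Adv. Math.}, 207:876--927, 2006.

\bibitem{bv} M.~Brion and M.~Vergne.
Arrangement of hyperplanes I. Rational functions and Jeffrey-Kirwan residue.
{\em Ann. Sci. \'Ecole Norm. Sup.}, 32:715--741, 1999.

\bibitem{clz} L.~Cassia, P.~Longhi, and M.~Zabzine.
Symplectic cuts and open/closed strings I. arXiv:2306.07329.

\bibitem{dh} J.~J. Duistermaat and G.~J. Heckman.
On the variation in the cohomology of the symplectic form of the reduced phase
space. {\em Invent. Math.}, 69:259--268, 1982.

\bibitem{gi:hom} A.~B. Givental.
Homological geometry I. Projective hypersurfaces.
{\em Selecta Math.}, 1:325--345, 1995.

\bibitem{gi:eq} A.~B. Givental.
Equivariant Gromov-Witten invariants.
{\em Internat. Math. Res. Notices}, (13):613--663, 1996.

\bibitem{gon} E.~Gonz\'alez.
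Quantum Kirwan and shift operators. arXiv:2612.20245.

\bibitem{gw:wall} E.~Gonz\'alez and C.~Woodward.
A wall-crossing formula for Gromov-Witten invariants under variation of git
quotient. arXiv:1208.1727.

\bibitem{gp} T.~Graber and R.~Pandharipande.
Localization of virtual classes. {\em Invent. Math.}, 135:487--518, 1999.

\bibitem{gk} V.~Guillemin and J.~Kalkman.
The Jeffrey-Kirwan localization theorem and residue operations in equivariant
cohomology. {\em J. Reine Angew. Math.}, 470:123--142, 1996.

\bibitem{hr} K.~Hori and M.~Romo.
Exact results in two-dimensional $(2,2)$ supersymmetric gauge theories with
boundary. arXiv:1308.2438.

\bibitem{ir:int} H.~Iritani.
An integral structure in quantum cohomology and mirror symmetry for toric
orbifolds. {\em Adv. Math.}, 222:1016--1079, 2009.

\bibitem{ir:shift} H.~Iritani.
Shift operators and toric mirror theorem.
{\em Geom. Topol.}, 21:315--343, 2017.

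\bibitem{ir:fourier} H.~Iritani.
Fourier analysis of equivariant quantum cohomology. arXiv:2501.18849.

\bibitem{jk} L.~C. Jeffrey and F.~C. Kirwan.
Localization for nonabelian group actions. {\em Topology}, 34:291--327, 1995.

\bibitem{pt} D.~Pomerleano and C.~Teleman.
Quantization commutes with reduction again: the quantum GIT conjecture I.
Preprint, 2024.

\bibitem{pr} A.~Pr\'ekopa.
On logarithmic concave measures and functions.
{\em Acta Sci. Math. (Szeged)}, 34:335--343, 1973.

\bibitem{tel} C.~Teleman.
Gauge theory and mirror symmetry. In {\em Proceedings of the International
Congress of Mathematicians, Seoul 2014}, Vol.~II.

\bibitem{qk1} C.~Woodward.
Quantum Kirwan morphism and Gromov-Witten invariants of quotients I.
{\em Transform. Groups}, 20:507--556, 2015.

\bibitem{qk2} C.~Woodward.
Quantum Kirwan morphism and Gromov-Witten invariants of quotients II.
{\em Transform. Groups}, 20:881--920, 2015.

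\bibitem{qk3} C.~Woodward.
Quantum Kirwan morphism and Gromov-Witten invariants of quotients III.
{\em Transform. Groups}, 20:1155--1193, 2015.

\end{thebibliography}
\end{document}
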